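\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\per}{\operatorname{per}}

\begin{document}

\title{All eccentricities of four-dimensional ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine explicitly when one four-dimensional symplectic ellipsoid embeds into another, for all real eccentricities of the domain and the target. Besides the volume, the obstructions consist of five infinite families and $39$ sporadic inequalities. None of them can be omitted, and at most one is stronger than the volume bound for any given domain and target. As a consequence we recover Cristofaro-Gardiner's theorem that only the targets of eccentricity $1$, $3/2$ and $2$ have an infinite staircase. We also obtain a counterpart in which the target varies: a domain has an infinite staircase exactly when its eccentricity is an integer greater than $3$.
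\end{abstract}

\section{Introduction}

\subsection{The main theorem}

Consider the open ellipsoids
\[ E(a_1,a_2)=\left\{\pi|z_1|^2/a_1+\pi|z_2|^2/a_2<1\right\}\subset\mathbb C^2 \]
with the standard symplectic form. After scaling, the question of which of them embed symplectically into which others is answered by the function
\[ c_b(a)=\min\{\lambda \mid E(1,a)\text{ embeds symplectically into }E(\lambda,\lambda b)\},\qquad a,b\ge1. \]
Nonsqueezing gives $c_b(a)=1$ for $a\le b$, and comparing volumes gives $c_b(a)\ge\sqrt{a/b}$.

Let $N_0(a)\le N_1(a)\le\cdots$ be the numbers $x+ay$ with $x,y\in\mathbb Z_{\ge0}$, listed with multiplicity. These are the ECH capacities of $E(1,a)$. By theorems of Hutchings \cite{qech} and McDuff \cite{m},
\begin{equation}\label{eq:ech}
c_b(a)=\sup_{k\ge1}N_k(a)/N_k(b).
\end{equation}
This supremum is hard to evaluate. McDuff and Schlenk \cite{ms} computed $c_1$ and found the Fibonacci staircase. Frenkel and M\"uller \cite{fm} computed $c_2$, and the other even integers $b$ were treated in \cite{cfs}. The staircase with which $c_{3/2}$ begins was found in \cite{cgk}, and further embeddings between ellipsoids are constructed in \cite{evans}. For general targets there is the following qualitative result.

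\begin{theorem}[Cristofaro-Gardiner \cite{cg}]\label{thm:cg}
If $b\notin\{1,3/2,2\}$ is rational, then $c_b$ agrees with $\sqrt{a/b}$ outside finitely many compact intervals, and is linear on each of them.
\end{theorem}

Cristofaro-Gardiner, Magill and McDuff \cite{cmm} later ruled out infinite staircases for irrational $b$, after special cases by Salinger \cite{sal}.

Our aim is to compute $c_b(a)$ for all $a$ and $b$. A \emph{pair} $P=(A\,|\,B)$ consists of two finite multisets of primitive integer vectors, which we write as formal sums. The vectors of $A$ have positive entries and those of $B$ have nonnegative entries. Put
\[ S_A(a)=\sum_{(x,y)\in A}\min(x,ay),\qquad T_B(b)=\sum_{(x,y)\in B}\max(x,by),\qquad \mu_P(a,b)=\frac{S_A(a)}{T_B(b)}. \]
We call $P$ \emph{obstructive} at $(a,b)$ if $\mu_P(a,b)>\sqrt{a/b}$.

Let $\phi_k(x,y)=((k-2)x-y,\,x)$. Let $\mathcal L$ be the set consisting of the $39$ pairs in Table~\ref{tab:spor} and the following families, which overlap slightly.

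\begin{itemize}
\item[(I)] For integers $j\ge0$ and $N>j^2$, the pair $\big((N+2j+1,1)\,\big|\,(N,1)+j(1,0)\big)$.

\item[(II)] For $m\ge1$, the pairs
\[ \big(m(2m+3,1)\,\big|\,(m+1)(2m-1,1)\big),\qquad \big(m(2m+4,1)+(1,1)\,\big|\,(m+1)(2m,1)\big). \]

\item[(III)] For $m\ge1$, the pairs
\begin{gather*}
\big(m(4m+3,2)\,\big|\,m(4m-1,2)+(2m-1,1)\big),\\
\big(m(4m+5,2)+(2m+3,1)\,\big|\,(m+1)(4m+1,2)\big).
\end{gather*}

\item[(IV)] Choose a row of
\[ \begin{array}{c|c|c|c}
k&w&d&\text{seeds}\\\hline
9&(1,1)&3&(2,1),\ (5,1)\\
8&(2,1)&4&(3,1),\ (5,1)\\
6&(3,2)&6&(2,1),\ (3,1)
\end{array} \]
and let $(x,y)$ be the image of a seed under $\phi_k^i$, $i\ge0$. Write $x+y=md+j$ with $0\le j<d$. Take the pair $\big((x,y)\,\big|\,mw+v_j\big)$, where $v_0$ is absent, $v_2=(1,0)$, $v_3=(1,1)$ and $v_4=(2,1)$. No other $j$ occurs.

\item[(V)] For $k\ge4$, let $(x,y)$ be the image of one of the seeds $(k-1,1)$, $(k-2,1)$ under $\phi_k^i$, $i\ge0$. Write $x+y=mk+j$ with $0\le j<k$. Take the pair $\big(m(k,1)+(j,1)\,\big|\,(x,y)\big)$, omitting $(j,1)$ if $j=0$.
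\end{itemize}

\begin{table}[p]
\centering\small
$\begin{array}{cc|l|l}
b&a&A&B\\\hline
1&7&(7,1)+(1,1)&3(1,1)\\
 &57/8&2(57,8)+(7,1)+(8,1)&48(1,1)\\
 &107/15&(107,15)+2(7,1)+(50,7)&64(1,1)\\
 &50/7&(50,7)+(7,1)+(8,1)&24(1,1)\\
 &93/13&(93,13)+2(7,1)&40(1,1)\\
 &36/5&(36,5)+(7,1)&16(1,1)\\
 &29/4&3(29,4)+(8,1)&35(1,1)\\
 &15/2&(15,2)+(7,1)&8(1,1)\\
 &8&2(8,1)+(1,1)&6(1,1)\\\hline
7/6&7/2&6(7,2)+(3,1)+(4,1)&4(7,6)\\
6/5&7/2&2(7,2)+(3,1)+(4,1)&2(6,5)\\
5/4&13/4&2(13,4)+(3,1)+(4,1)&4(5,4)\\
 &10/3&(10,3)+(3,1)+(4,1)&2(5,4)\\
 &7/2&(7,2)+(4,1)&(5,4)+(1,1)\\
9/7&7/2&2(7,2)+(3,1)&(9,7)+(1,1)\\
4/3&5&6(5,1)+(1,1)&4(4,3)\\
7/5&13/4\,^*&2(13,4)+2(3,1)&3(7,5)\\
 &10/3&(10,3)+(3,1)&(7,5)+(1,1)\\\hline
3/2&21/5&2(21,5)+(4,1)+(5,1)&10(3,2)\\
 &17/4&(17,4)+(4,1)+(5,1)&5(3,2)\\
 &13/3&(13,3)+(4,1)&3(3,2)+(1,0)\\
 &9/2&(9,2)+(4,1)&2(3,2)+(1,1)\\
 &5&2(5,1)+(1,1)&2(3,2)\\\hline
5/3&5&5(5,1)+(1,1)&3(5,3)\\
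7/4&5&14(5,1)+(1,1)&6(7,4)\\\hline
2&43/7&2(43,7)+(6,1)+(7,1)&28(2,1)\\
 &37/6&(37,6)+(6,1)+(7,1)&14(2,1)\\
 &31/5&(31,5)+(6,1)&10(2,1)+(1,0)\\
 &19/3&(19,3)+(6,1)&7(2,1)\\
 &13/2&2(13,2)+(7,1)&9(2,1)\\
 &7&2(7,1)+(1,1)&4(2,1)\\\hline
7/3&13/3\,^*&2(13,3)+(4,1)&3(7,3)+(1,0)\\
 &9/2&(9,2)+(4,1)&(7,3)+(2,1)\\
5/2&19/4&2(19,4)+(5,1)&6(5,2)+(1,0)\\
 &6&5(6,1)+(1,1)&4(5,2)\\
3&8&6(8,1)+(1,1)&10(3,1)\\
10/3&11/2\,^*&2(11,2)+(5,1)&2(10,3)+(1,0)\\
7/2&17/3&(17,3)+(11,2)&3(7,2)+(1,0)\\
 &7&14(7,1)+(1,1)&10(7,2)
\end{array}$
\caption{The sporadic pairs. Each is obstructive at the point $(a,b)$ shown. The three starred pairs are found in Lemma~\ref{lem:last}.}
\label{tab:spor}
\end{table}

\begin{theorem}\label{thm:main}
For all real numbers $a\ge b\ge1$,
\[ c_b(a)=\max\Big(\big\{\sqrt{a/b}\,\big\}\cup\big\{\mu_P(a,b)\mid P\in\mathcal L\big\}\Big). \]
Every pair in $\mathcal L$ is obstructive somewhere, and no two are obstructive at the same point.
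\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item Family (IV) gives the staircases of \cite{ms,fm,cgk}. The sporadic pairs with $b=1,2$ correspond to classes found in \cite{ms,fm}. The pairs (I) with $N$ even and the second series in (II) correspond to those of \cite{cfs}.
\item The theorem completes the graph of $c_{3/2}$. Six more steps follow its staircase, and the last one ends at $a=121/24$.
\item The sporadic obstructions can be very slight. For instance $c_{7/5}(13/4)=32/21=1.5238\ldots$, while the volume bound is $1.5236\ldots$.
\end{itemize}
\end{remark}

\subsection{Special eccentricities}

Since Theorem~\ref{thm:main} describes $c_b(a)$ in both variables, it can be read in either direction. By a \emph{singular point} we mean a point of nondifferentiability.

\begin{corollary}\label{cor}\leavevmode
\begin{itemize}
\item[(i)] The conclusion of Theorem~\ref{thm:cg} holds for every real $b\notin\{1,3/2,2\}$.
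\item[(ii)] For fixed real $a\ge1$, the function $b\mapsto c_b(a)$ has infinitely many singular points if and only if $a$ is an integer and $a\ge4$.
\end{itemize}
\end{corollary}

Part (i) recovers the results of \cite{cg,cmm} quoted above. The staircases in part (ii) come from family (V).

\section{Proof of the main theorem}

\subsection{Outline of the argument}

A pair encodes a concave and a convex lattice path, as in \cite{concave,cc}, and hence a divisor class on a toric surface. In \S\ref{sec:unique} we show that wherever $c_b(a)$ exceeds the volume bound, exactly one obstructive pair is an exceptional class, and this pair computes $c_b(a)$. The statement is modelled on the uniqueness of supraminimal curves in \cite{dhkrs}. It lets us ignore hidden obstructions such as the ghost stairs of \cite{ms}.

In \S\ref{sec:center} we attach to each such pair a rational point, its center, and derive an inequality there. This is a two-variable form of the center and error vector method of \cite{ms}. The main term is a difference of perimeters, like the one behind the accumulation point theorem of \cite{chmp}.

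In \S\ref{sec:known} we show that the pairs in $\mathcal L$ are exceptional, so that no other pair has its center where they are obstructive. In \S\ref{sec:bound} we show that only finitely many possible centers remain, and in \S\ref{sec:last} we go through them.

Three steps are finite computations: the Cremona reduction of the pairs in Table~\ref{tab:spor}, and the enumerations in Lemmas~\ref{lem:list} and~\ref{lem:last}, whose results we tabulate. On the lines $b=1$ and $b=2$ we rely on \cite{ms,fm}.

\subsection{One obstruction at each point}\label{sec:unique}

For pairs $P=(A\,|\,B)$ and $P'=(A'\,|\,B')$ define
\[ A\cdot A'=\sum_{A\times A'}\min(xy',x'y),\qquad B\cdot B'=\sum_{B\times B'}\max(xy',x'y),\qquad P\cdot P'=B\cdot B'-A\cdot A', \]
\[ \per(P)=\sum_B(x+y+1)-\sum_A(x+y-1),\qquad \chi(P)=1+\tfrac12\big(P\cdot P+\per(P)\big). \]
Comparing term by term gives $A\cdot A'\ge S_AS_{A'}/a$ and $B\cdot B'\le T_BT_{B'}/b$. Therefore
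\begin{equation}\label{eq:neg}
P\cdot P'<0\quad\text{if $P$ and $P'$ are obstructive at the same point.}
\end{equation}

\begin{lemma}\label{lem:ech}
We have $c_b(a)=\sup\{\mu_P(a,b)\mid\chi(P)\ge1\}$.
\end{lemma}

\begin{proof}
Associate to $(x,y)$ the triangle with vertices $(0,0),(x,0),(0,y)$. Let $\Pi_B$ be the Minkowski sum of the triangles of $B$. Let $\Pi_A$ be the Minkowski sum of the closed complements, in the first quadrant, of the triangles of $A$. Then $T_B(b)$ is the maximum of $x+by$ on $\Pi_B$, and $S_A(a)$ is the minimum of $x+ay$ on $\Pi_A$.

Let $k$ be the number of lattice points of the quadrant outside $\Pi_A$. By Pick's formula, $\Pi_B$ contains $k+\chi(P)$ lattice points. So $\chi(P)\ge1$ gives $N_k(a)\ge S_A(a)$ and $N_k(b)\le T_B(b)$.

Conversely, given $k$, take the convex hulls of the lattice points of the quadrant with $x+ay\ge N_k(a)$ and of those with $x+by\le N_k(b)$. They define a pair with $\chi\ge1$ and $\mu_P=N_k(a)/N_k(b)$. Now apply \eqref{eq:ech}.
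\end{proof}

Let $Z$ be a toric blowup of $\mathbb{CP}^2$, in at least three steps, whose rays other than $(1,0)$ and $(0,1)$ lie in the open positive quadrant or the closed negative quadrant. The curves of these other rays, which we call \emph{boundary curves}, form a basis of $\operatorname{Pic}Z$. Identify a vector $(x,y)$ of $A$ with the element of the dual basis belonging to the ray $(y,x)$, and a vector of $B$ with the one belonging to $-(y,x)$. Any finite set of pairs lives on some $Z$, compatibly with further blowups.

The pairs on $Z$ are then the classes meeting every boundary curve nonnegatively. By the mixed area formula for toric divisors, $P\cdot P'$ is the intersection number and $\per(P)=-K_Z\cdot P$. Thus $\chi$ is the holomorphic Euler characteristic.

A class is \emph{exceptional} if Cremona moves carry it to the class of an exceptional divisor. An exceptional pair satisfies
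\begin{equation}\label{eq:exc}
P\cdot P=-1,\qquad\per(P)=1.
\end{equation}
Let $Z'$ be the blowup of $\mathbb{CP}^2$ at the same number of very general points. On $Z'$ every exceptional class is represented by an irreducible curve \cite{nagata}. In particular, distinct exceptional classes have nonnegative intersection; see also \cite[Prop.~1.2.12]{ms}.

\begin{proposition}\label{prop:unique}
At each point $(a,b)$ at most one exceptional pair is obstructive. If $c_b(a)>\sqrt{a/b}$, then there is such a pair $P$, and $c_b(a)=\mu_P(a,b)$.
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{eq:neg}. For existence, first let $a=p/q$ and $b=r/l$ be rational, and take $\sqrt{a/b}\le\lambda<c_b(a)$. The real class
\begin{equation}\label{eq:Omega}
\Omega=\big(\tfrac1q(p,q)\,\big|\,\tfrac\lambda l(r,l)\big)
\end{equation}
satisfies $\Omega\cdot P=\lambda T_B-S_A$ and $\Omega\cdot\Omega=\lambda^2b-a\ge0$, and it meets the boundary curves nonnegatively.

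Let $H$ be the class of a line, and consider the classes $D$ with
\[ \chi(D)\ge1,\qquad D\cdot H\ge0,\qquad\Omega\cdot D<0. \]
By Lemma~\ref{lem:ech} there is one on a suitable $Z$. By Riemann--Roch, the first two conditions make a class effective on both $Z$ and $Z'$. Choose $D$ of least degree with respect to an ample divisor on $Z$. Note that if $C$ is a boundary curve or an exceptional class, then $\chi(D-C)=\chi(D)-D\cdot C-1$.

If $D\cdot C<0$ for a boundary curve $C$, then $D-C$ is effective and satisfies the three conditions, contradicting minimality. So $D$ is a pair.

Suppose that $D$ meets every exceptional class nonnegatively. Cremona moves then bring it to the form $(d;m_1,m_2,\dots)$ with $m_1\ge m_2\ge\dots\ge0$ and $d\ge m_1+m_2+m_3$. In this form $d^2-\sum m_i^2\ge m_3(3d-\sum m_i)$, which together with $\chi(D)\ge1$ gives $D\cdot D\ge0$. The Hodge index theorem now gives $\Omega\cdot D\ge0$, a contradiction.

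So $D\cdot C<0$ for some exceptional class $C$. Then $D-C$ is effective on $Z'$ and has $\chi\ge1$, so it is effective on $Z$. Minimality forces $\Omega\cdot(D-C)\ge0$. Hence $\Omega\cdot C<0$, and minimality gives $D=C$.

Thus some exceptional pair has $\mu_P>\lambda$. By uniqueness it does not depend on $\lambda$, so $\mu_P=c_b(a)$.

Finally, the functions $\log\mu_P$ and $\log c_b(a)$ are uniformly Lipschitz in $(\log a,\log b)$. If $c_b(a)>\sqrt{a/b}$ at a real point, the pairs found at nearby rational points are therefore obstructive at that point. So they all coincide, and the claim follows by continuity.
\end{proof}

Write $U(P)$ for the open subset of $[1,\infty)^2$ on which $P$ is obstructive. The pair $\Gamma=((1,1)\,|\,(1,0))$ is exceptional and has $U(\Gamma)=\{a<b\}$. Every other exceptional pair therefore has $U(P)\subset\{a>b\}$.

\subsection{The center of a pair}\label{sec:center}

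Fix $(a,b)$. The \emph{slope} of $v=(x,y)$ is $x/y$. Put
\[ \eta_v=\min(x/a,y),\quad\theta_v=|x-ay|\quad(v\in A);\qquad
\eta_v=\max(x/b,y),\quad\theta_v=|x-by|\quad(v\in B). \]
Define the \emph{errors} $e_A=A\cdot A-S_A^2/a$, $e_B=T_B^2/b-B\cdot B$ and $e=e_A+e_B$. Expanding gives
\begin{equation}\label{eq:error}
e_A=\sum\min(\eta_v\theta_{v'},\,\eta_{v'}\theta_v),
\end{equation}
summed over those $(v,v')\in A\times A$ whose slopes lie on the same side of $a$. The same formula holds for $e_B$, with $b$ in place of $a$. If \eqref{eq:exc} holds, then $S_A^2/a-T_B^2/b=1-e$. So such a pair is obstructive exactly where $e<1$, and there every vector has $\eta_v\theta_v<1$.

For the rest of this subsection, $P\ne\Gamma$ is an exceptional pair with $U(P)\neq\emptyset$.

\begin{lemma}\label{lem:center}
There is a point $(p/q,r/l)\in U(P)$ such that $A$ contains $(p,q)$ and $B$ contains $(r,l)$. Every vector of $A$ lies on the Stern--Brocot path from $(1,1)$ to $(p,q)$. Every vector of $B$ other than $(1,0)$ lies on the path from $(\lfloor r/l\rfloor,1)$ to $(r,l)$.
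\end{lemma}

\begin{proof}
If $B$ were a multiple of $(1,0)$, then \eqref{eq:exc} would give $P=\Gamma$. So both $S_A(a)/\sqrt a$ and $\sqrt b/T_B(b)$ attain maxima on $[1,\infty)$. The maximizing point $(a,b)$ lies in $U(P)$, so $a>b\ge1$.

A function $(X+Ya)/\sqrt a$ with $X,Y\ge0$ has no local maximum. Hence $a$ is a corner of $S_A$, that is, a slope in $A$. If $b$ is not a corner of $T_B$, then either $b=1$, or $T_B=X+Yb$ near $b$ and $b=X/Y$. In both cases $T_B^2/b$ is an integer. Then $e_B=0$, and $b$ is a slope in $B$ after all.

For $v\in A$, the inequality $\eta_v\theta_v<1$ says that $|x/y-a|<1/y^2$ or $|y/x-1/a|<1/x^2$. Either one puts $a$ strictly between the slopes of the two Farey parents of $v$, so $v$ is on the path to $(p,q)$. The same applies to $B$, where a vector $(x,1)$ with $x<\lfloor b\rfloor$ is excluded because it has $\eta\theta\ge1$.
\end{proof}

We call this point the \emph{center} of $P$. At any rational point $a=p/q>b=r/l$, in lowest terms, set
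\[ n=\lfloor b\rfloor,\qquad\alpha=\sqrt{b/a},\qquad\beta=\sqrt{ab},\qquad t=1-\alpha,\qquad\Delta=\alpha+\beta-1-b=t(\beta-1). \]
Thus $E(\alpha,\beta)$ is the scaling of $E(1,a)$ with the volume of $E(1,b)$. Let $\ell(x)$ be the sum of the partial quotients of $x$, and define
\begin{align*}
G&=\Delta-\frac\alpha q-\frac1l,\\
W&=\left[\ell(a)-\frac{(a+1-1/q)^2}{a}\right]+\left[\frac{(b+1+1/l)^2}{b}+\ell(b)-n-8\right].
\end{align*}
At the center of $P$, put $H_A=\sum_A\eta_v$, $H_B=\sum_B\eta_v$ and $h=H_A/\alpha$. Obstructiveness means $h>H_B$. Hence
\begin{equation}\label{eq:h}
h\ge q/\alpha,\qquad h>l.
\end{equation}
Finally let $\kappa$ be the sum, over all vectors of $P$, of
\[ \kappa_v=\eta_v\big(a+1-\tfrac1q\big)-(x+y-1)\quad(v\in A),\qquad
\kappa_v=(x+y+1)-\eta_v\big(b+1+\tfrac1l\big)\quad(v\in B). \]
The vectors $(p,q)\in A$ and $(r,l)\in B$ contribute to neither $e$ nor $\kappa$.

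\begin{lemma}\label{lem:key}
At the center, $1+hG<\kappa\le\sqrt{eW}$.
\end{lemma}

\begin{proof}
The equation $\per(P)=1$ reads
\[ \kappa-1=h(\alpha+\beta-\alpha/q)-H_B(b+1+1/l), \]
and the right side exceeds $hG$.

The path to $(p,q)$ spans the lattice of $\ell(a)$ exceptional divisors. There $A$ is a vector of multiplicities, with squared length $A\cdot A$ and coordinate sum $\sum_A(x+y-1)$. The class $\frac1q(p,q)$ has squared length $a$ and coordinate sum $a+1-1/q$. Project $A$ and $(1,\dots,1)$ orthogonally to this class. Their squared lengths become $e_A$ and the first bracket of $W$, and their inner product becomes $-\sum_A\kappa_v$.

The vectors allowed in $B$ span the Picard group of a Hirzebruch surface blown up $\ell(b)-n$ times, so $K^2=8-\ell(b)+n$ there. The class $\frac1l(r,l)$ has square $b$ and anticanonical degree $b+1+1/l$, and its orthogonal complement is negative definite. The projections of $B$ and $-K$ to that complement have squares $-e_B$ and minus the second bracket of $W$. Their product is $\sum_B\kappa_v$.

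The Cauchy--Schwarz inequality now gives $\kappa\le\sqrt{eW}$.
\end{proof}

Since $W$ grows with $b$, we need one more lower bound on $h$.

\begin{lemma}\label{lem:height}
Suppose that $P$ is not in family (I). At the center, $th>1$ if $(1,1)\notin A$, and $th>1-1/a$ if $(1,1)\in A$.
\end{lemma}

\begin{proof}
Let $(X_A,Y_A)$ and $(X_B,Y_B)$ be the vector sums of $A$ and $B$. Then $Y_B-Y_A=P\cdot\Gamma\ge0$, and
\[ th=h-H_A>H_B-H_A\ge Y_B-Y_A. \]
A vector $(1,1)$ in $A$ improves the last inequality by $1-1/a$. So we may assume that $Y_A=Y_B=Y$ and $(1,1)\notin A$, and we must show that $P$ is in (I).

Let $j$ be the multiplicity of $(1,0)$ in $B$, and let $\nu$ be the number of other vectors in $P$. Among these $\nu$ vectors, only one in $A$ with $x<ay$ can have $\theta\ge1$, since the others have $\eta\ge1$. Such a vector satisfies $a>x\theta\ge x+\theta-1=ay-1$. So it has $y=1$ and $\eta\theta\ge1-1/a\ge1/2$, and there is at most one. As $x\ge2$, it also has $\theta<x/(x-1)\le2$. At least two vectors have $\theta=0$, so the sum of $\theta$ over the $\nu$ vectors is at most $\nu-1$.

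Let $\delta$ be the sum of $|xy'-x'y|$ over all choices of two of the $\nu$ vectors, both from $A$ or both from $B$. The equations \eqref{eq:exc} become
\[ (X_A-X_B-j)Y-\delta=1,\qquad X_A-X_B-j=\nu-1. \]
Since $|xy'-x'y|\le\theta y'+\theta'y$, we get $(\nu-1)Y-1=\delta\le(Y-1)(\nu-1)$. Hence $\nu=2$, $\delta=0$ and $Y=1$. So $P$ has the form in (I), and $e=j^2/N<1$.
\end{proof}

\subsection{The listed pairs are exceptional}\label{sec:known}

\begin{lemma}\label{lem:contact}
Let $P$ satisfy \eqref{eq:exc} and be obstructive along an open segment. Suppose that the segment has a rational endpoint at which $G\ne0$ and no exceptional pair is obstructive. Then $P$ is exceptional.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ech}, Proposition~\ref{prop:unique} and connectedness, a single exceptional pair $P'$ is obstructive along the whole segment. Form the class \eqref{eq:Omega} at the endpoint, with $\lambda=\sqrt{a/b}$. Then $\Omega\cdot\Omega=\Omega\cdot P=\Omega\cdot P'=0$. By \eqref{eq:neg}, $(P-P')^2\ge0$, so the Hodge index theorem makes $P-P'$ a multiple of $\Omega$. But $\per(P-P')=0$, while $\per(\Omega)=-G/\alpha\ne0$. Hence $P=P'$.
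\end{proof}

Let $z_k\ge1$ be the root of $z+1/z=k-2$.

\begin{proposition}\label{prop:known}
Every pair in $\mathcal L$ is exceptional and is obstructive somewhere. The sets $U(P)$ from a row of (IV) cover a dense subset of the segment $\{b=b_k,\ b_k\le a\le z_k\}$, where $b_k$ is the slope of $w$. Those from (V) cover a dense subset of $\{a=k,\ z_k\le b\le k\}$.
\end{proposition}

\begin{proof}
\emph{Step 1.} For (I)--(III) and Table~\ref{tab:spor}, the equations \eqref{eq:exc} are checked by substitution. We have $e<1$ at $(N+2j+1,N)$ for (I), at the points $(N+4,N)$ for (II), at the points $(N+\frac52,N+\frac12)$ for (III), and at the points shown in the table.

To perform Cremona moves, let $\mathbf w(x,y)$ list the sides of the squares in the Euclidean decomposition of an $x\times y$ rectangle. The class of each of these pairs is
\[ \Big(\sum_Bx\,;\ \sum_B\mathbf w(x-y,x),\ \sum_A\mathbf w(x,y)\Big), \]
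where lists are added entry by entry. For (I) this is $(d;d-1,1^{\times2d})$, which is exceptional.

A Cremona move involving the first multiplicity $m_1$ preserves $Y=d-m_1$, and replaces two other multiplicities $m',m''$ by $Y-m',Y-m''$. For (II), use such moves to turn the multiplicities $Y-1$ into $1$, and all but one of the multiplicities $Y$ into $0$. The result has the form $(d;d-1,1^{\times2d})$. For (III), the same moves followed by two moves based at the remaining $Y$ give this form. The first pair in each of (II) and (III) has no multiplicity $Y$, but these two belong to (IV).

The pairs in Table~\ref{tab:spor} are reduced directly, by moves on the three largest multiplicities. For example, the pair at $(13/4,7/5)$ gives
\begin{align*}
(21;10^{\times3},6^{\times3},3^{\times2},2^{\times4})&\to(12;6^{\times3},3^{\times2},2^{\times4},1^{\times3})\to(6;3^{\times2},2^{\times4},1^{\times3})\\
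&\to(4;2^{\times3},1^{\times5})\to(2;1^{\times5}).
\end{align*}

\emph{Step 2.} We turn to (IV) and (V). The map $\phi_k$ negates $x+y$ modulo $k$ and preserves $Q=(x+y)^2-kxy$. This determines the remainders $j$, and hence the error of $B$ at $b=b_k$ in (IV) and of $A$ at $a=k$ in (V). Checking the seeds gives $Q=-k(1-e_B)$ in (IV) and $Q=k(1-e_A)$ in (V). These identities say that $P\cdot P=-1$, and $\per(P)=1$ holds by construction.

On the line $b=b_k$, respectively $a=k$, the pair is obstructive on the open interval with endpoints
\[ \frac{(x+y)^2}{ky^2}\qquad\text{and}\qquad\frac{kx^2}{(x+y)^2}. \]
Interlace the orbits of the two seeds, taking the seeds in the order listed. Consecutive terms satisfy $kxy'=(x+y)(x'+y')$, because this holds in the first two cases and is preserved by $\phi_k$. So consecutive intervals share an endpoint. The intervals start at $b_k$, respectively $k$, and converge to $z_k$. This gives the covering statement.

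The first pair of each sequence is in (I). At the shared endpoints $G<0$, because $\alpha+\beta<\sqrt{kb}=b+1+1/l$ in (IV) and $\beta<b+1$ in (V). No exceptional pair is obstructive on the boundary of $U(P)$ when $P$ is exceptional. So Lemma~\ref{lem:contact} shows inductively that all the pairs are exceptional.
\end{proof}

Let $R$ be the set of points with $a>b>1$ and $b\neq2$ that lie outside the closure of the union of the $U(P)$ from (I)--(V). Its points have the following properties.
\begin{itemize}
\item[(R1)] We have $\beta>n+1$ and $\alpha<\frac{n+1}{n+2}$, and hence $a>n+2$. This comes from (I) with $j=0$ and $N=n,n+1$.
\item[(R2)] If $n\ge2$, then $\beta<b+1$ or $\alpha<\frac{b+1}{n+3}$. This comes from (I) with $j=1$ and $N=n$.
\item[(R3)] If $a$ is an integer, then $a\ge5$ and $\beta<a-2$. This comes from (V) with $k=a$, and (I) with $j=1$ and $N=a-3$.
\item[(R4)] If $b=3/2$ then $a>25/6$, and if $b=4/3$ then $a>49/12$. This comes from (IV) with $k=6$, and (V) with $k=4$ and $(x,y)=(3,2),(4,3)$.
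\end{itemize}

\subsection{Bounding the remaining centers}\label{sec:bound}

Put $F=1+G\max(q/\alpha,\,l,\,1/t)$. Call a rational point of $R$ a \emph{candidate} if
\begin{equation}\label{eq:test}
G<0\qquad\text{or}\qquad F^2<W.
\end{equation}

\begin{lemma}\label{lem:cand}
If the center of an exceptional pair lies in $R$, then it is a candidate.
\end{lemma}

\begin{proof}
Assume $G\ge0$. Lemma~\ref{lem:key} gives $(1+hG)^2<W$, and in particular $W>1$. By \eqref{eq:h} and Lemma~\ref{lem:height}, it remains to prove $1+G/t<\sqrt W$ when $(1,1)\in A$.

If $a<4$, then $1/t<3<q/\alpha$ by (R1), and we are done. Let $a\ge4$. The vector $(1,1)$ has $\kappa_v<1/a$ and error $1-1/a$. Applying the Cauchy--Schwarz argument to the other vectors gives $\kappa<1/a+\sqrt{W/a}$. Therefore
\[ 1+\frac Gt\le\frac a{a-1}(1+hG)<\frac{1+\sqrt{aW}}{a-1}\le\sqrt W.\qedhere \]
\end{proof}

It is convenient to write $G=\alpha(L-1/q)=M-1/l$, where
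\[ L=\frac{\Delta-1/l}{\alpha}=a+1-\Big(b+1+\frac1l\Big)\sqrt{\frac ab},\qquad
M=\Delta-\frac\alpha q=\Big(a+1-\frac1q\Big)\sqrt{\frac ba}-b-1. \]
If $G<0$, then $qL<1$ and $lM<1$. If $G\ge0$, then
\begin{equation}\label{eq:F}
F=\max(qL,\ lM,\ F_0),\qquad F_0=1+\frac Gt=\beta-\frac{\alpha/q+1/l}{t}.
\end{equation}

\begin{lemma}\label{lem:finite}
Every candidate has either $n\le11$ and $q,l<300$, or $12\le n\le45$ and $q,l\le30$. There are finitely many candidates.
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that $L,M>1/12$ on $R$, and $L,M>1/3$ when $n\ge12$.

For fixed $b$, $\Delta$ decreases with $\alpha$. So (R1) gives both $\Delta>\frac n{n+2}$ and $\Delta>\frac b{n+1}-\frac1{n+2}$. This proves the claim about $L$ for $l\ge2$, except when $b=3/2$ or $4/3$. In those cases (R4) gives $\Delta>3/5$ and $\Delta>4/7$. If $l=1$, then $n\ge3$, and (R2) gives $\Delta>\frac{2n}{n+1}-\frac2{n+3}$, which suffices.

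If $q=1$, then $M=\beta-\beta^2/a-1$ with $\sqrt a<\beta<a-2$, so $M>1-4/a\ge1/5$. If $q,n\ge2$, then (R1) gives $M>\frac{n-1}{2n+4}$. Let $q\ge2$ and $n=1$. For $\alpha\le1/2$ we have $\Delta>1/2$, so $M>1/4$. For $1/2<\alpha<2/3$, the inequality $a\ge3+1/q$ gives $M\ge4\alpha-1-\frac72\alpha^2>1/9$.

\emph{Step 2.} We show that $F_0>(n-5)/4$ when $n\ge12$. In particular $G>0$ there.

Suppose $\beta<b+1$. Then $q,l\ge2$, and (R1) gives $|a-b-2|<1/n$. So $ql>n$ or $a=b+2$. In the second case $q=l\ge3$, because (III) excludes $q=l=2$. Either way $1/q+1/l\le2/3$, and $F_0>n+1-\frac23(n+2)$.

Suppose $\beta\ge b+1$ and $q\ge2$. Then (R2) gives $t>(1+1/l)/(n+3)$, so $F_0>n+1-\frac34(n+3)$.

Finally, if $q=1$, then
\[ F_0=\beta+1-\Big(1+\frac1l\Big)\Big(1+\frac\beta{a-\beta}\Big). \]
For $l\ge2$, (R3) gives $F_0>(\beta-2)/4$. For $l=1$, (R3) and the families (I) and (II) give $a\ge n+6$. Then $a-\beta\ge3$ and $F_0\ge\beta/3-1$.

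\emph{Step 3.} From $\ell(a)\le\lfloor a\rfloor+q$ and $\ell(b)\le n+l$, with $\ell(x)=x$ for integers, we get $W\le q+l+b-4$. If $G<0$, then $n\le11$ and $q,l<12$. Let $G\ge0$. For $n\le11$, Step~1 and \eqref{eq:F} give $F^2<24F+8$, so $F<25$ and $q,l<300$. For $n\ge12$, Steps~1 and~2 give $F^2<10F+2$, so $F<10.2$, $n\le45$ and $q,l\le30$. In all cases $L$ is bounded, and hence so is $a$.
\end{proof}

\subsection{The last candidates}\label{sec:last}

\begin{lemma}\label{lem:list}
Every candidate with $G<0$ is one of the unstarred points in Table~\ref{tab:spor}. Every candidate with $G\ge0$ appears in Table~\ref{tab:cand}.
\end{lemma}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
$\begin{array}[t]{c|c|l}
a&M>&b\\\hline
7/2&.133&\frac{11}9,\frac{13}{10},\frac{13}{11},\frac{14}{11},\frac{15}{13},\frac{16}{13},\frac{17}{13}\\
10/3&.185&\frac97,\frac{10}7,\frac{11}8,\frac{11}9,\frac{13}9,\frac{16}{11}\\
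11/3&.259&\frac54,\frac65,\frac85,\frac76,\frac87,\frac98,\frac{10}9\\
13/4&.222&\frac75,\frac97,\frac{10}7,\frac{11}8\\
9/2&.234&\frac{11}5,\frac{12}5,\frac{13}6\\
13/3&.312&\frac{11}5,\frac{12}5\\
11/2&.28&\frac{17}5\\[1ex]
b&L>&a\\\hline
3/2&.166&\frac{22}5,\frac{30}7,\frac{38}9,\frac{46}{11}\\
5/4&.2&\frac{17}5,\frac{23}7,\frac{29}9\\
6/5&.333&\frac{17}5\\
7/5&.25&\frac{16}5,\frac{19}6
\end{array}
\qquad
\begin{array}[t]{c|c|l}
b&L>&a\\\hline
9/7&.333&\frac{16}5,\frac{19}6,\frac{22}7,\frac{25}8\\
11/8&.343&\frac{16}5,\frac{19}6\\
5/2&.205&\frac{24}5,\frac{29}6,\frac{33}7,\frac{34}7,\frac{39}8\\
7/3&.259&\frac{13}3,\frac{17}4,\frac{21}5,\frac{25}6\\
9/4&.333&\frac92,\frac{13}3,\frac{17}4,\frac{21}5\\
7/2&.245&\frac{23}4,\frac{28}5,\frac{39}7\\
10/3&.375&\frac{11}2,\frac{16}3,\frac{21}4\\
13/4&.453&\frac{11}2,\frac{16}3\\
9/2&.3&\frac{20}3,\frac{33}5\\
13/3&.44&\frac{13}2,\frac{19}3,\frac{25}4\\
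11/2&.33&\frac{23}3,\frac{38}5\\
16/3&.48&\frac{15}2,\frac{22}3\\
13/2&.34&\frac{43}5
\end{array}$
\caption{The candidates with $G\ge0$, arranged on vertical and horizontal lines. The middle column bounds $M$ or $L$ on the part of the line that lies in $R$.}
\label{tab:cand}
\end{table}

\begin{proof}
This is a direct evaluation of \eqref{eq:test} in the range given by Lemma~\ref{lem:finite}. It is best done one line at a time, fixing the coordinate with the smaller denominator. On $R$, $L$ increases along a horizontal line and $M$ is concave along a vertical one, so each is bounded below by its values at the ends. The inequality $(qL)^2<W$ or $(lM)^2<W$ then bounds the other denominator. It helps to know that $\ell(p/q)-\lfloor p/q\rfloor\le(q+3)/2$ unless $p\equiv\pm1\pmod q$.

We illustrate this on the line $a=7/2$, where the lower bound is smallest. By (R1) and the first pair in (III), we have $8/7<b<4-\sqrt7$, so $0.133<M\le1/7$. Apart from $4/3$, which (R4) excludes, the fractions in this interval with $l\le8$ are $\frac54,\frac65,\frac76,\frac97$. They have $G<0$ and appear in Table~\ref{tab:spor}. For $l\ge9$ we have $G>0$, and a candidate satisfies
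\[ (0.133\,l)^2<W<\ell(b)-4\le(l-3)/2. \]
So $l\le24$. Evaluating \eqref{eq:test} at the few fractions with $\ell(b)$ this large leaves the seven in the first row of Table~\ref{tab:cand}.
\end{proof}

\begin{lemma}\label{lem:last}
An exceptional pair whose center is a candidate with $G\ge0$ is one of the three starred pairs in Table~\ref{tab:spor}.
\end{lemma}

\begin{proof}
Write $A=A_0+g(p,q)$ and $B=B_0+g'(r,l)$, where $g,g'\ge1$ and $A_0,B_0$ consist of the remaining vectors. The numbers $e$ and $\kappa$ depend only on $A_0$ and $B_0$. At a given center, Lemma~\ref{lem:center} and the condition $e<1$ leave finitely many choices for $(A_0,B_0)$, and \eqref{eq:error} lists them. By Lemmas~\ref{lem:key} and~\ref{lem:height} we need
\begin{equation}\label{eq:final}
\kappa>1+G\max\Big(\frac{q+\sum_{A_0}\eta_v}{\alpha},\ \ l+\sum_{B_0}\eta_v,\ \ \frac1t\Big),
\end{equation}
where $1/t$ is omitted if $(1,1)\in A_0$.

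As an example take $(7/2,11/9)$, where $G>0.0304$ and \eqref{eq:final} only just fails. The available vectors are
\[ \renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccc|cccc}
&\multicolumn{4}{c|}{\text{in }A_0}&\multicolumn{4}{c}{\text{in }B_0}\\
&(1,1)&(2,1)&(3,1)&(4,1)&(1,0)&(1,1)&(5,4)&(6,5)\\\hline
\eta_v\theta_v&5/7&6/7&3/7&1/2&9/11&2/9&5/11&5/9\\
\kappa_v&1/7&2/7&3/7&0&1/11&2/3&5/11&1/3
\end{array} \]
The only choice with $e<1$ and $\kappa>1+9G$ is $A_0=0$, $B_0=2(1,1)$. It has $\kappa=4/3<1+11G$, so it violates \eqref{eq:final}.

Doing the same at every point of Table~\ref{tab:cand} leaves the fourteen cases below. The fourth column is the equation $\per(P)=1$. The last column comes from $g'l<h<(\kappa-1)/G$, and is omitted when parity already rules out a solution.
\[ \begin{array}{c|c|c|l|c}
(a,b)&A_0&B_0&\text{equation}&g'\le\\\hline
(13/4,\,7/5)&2(3,1)&0&13g'=16g+7&3\\
(13/3,\,7/3)&(4,1)&(1,0)&11g'=15g+3&6\\
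(11/2,\,10/3)&(5,1)&(1,0)&14g'=12g+4&4\\\hline
(16/5,\,7/5)&2(3,1)&0&13g'=20g+7&2\\
(17/4,\,7/3)&2(4,1)&0&11g'=20g+9&3\\
(17/4,\,7/3)&(4,1)&(1,0)+(2,1)&11g'=20g-1&4\\
(21/5,\,7/3)&(4,1)&(1,0)+(2,1)&11g'=25g-1&2\\
(25/6,\,7/3)&2(4,1)&(2,1)&11g'=30g+5&4\\
(13/2,\,13/3)&0&2(1,0)&17g'=14g-3&2\\
(23/3,\,11/2)&0&2(1,0)&14g'=25g-3&3\\
(16/3,\,10/3)&(5,1)&(1,0)+(3,1)&14g'=18g-1&\\
(20/3,\,9/2)&0&2(1,0)&12g'=22g-3&\\
(20/3,\,9/2)&(6,1)&(1,0)&12g'=22g+5&\\
(15/2,\,16/3)&(7,1)&(1,0)+(5,1)&20g'=16g-1&
\end{array} \]
The first three rows have the unique solutions $(g,g')=(2,3)$, $(2,3)$ and $(2,2)$, which give the starred pairs. The other rows have none.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:ech} and Propositions~\ref{prop:unique} and~\ref{prop:known}, it suffices to show that every exceptional pair $P\ne\Gamma$ with $U(P)\ne\emptyset$ belongs to $\mathcal L$. By uniqueness, this holds as soon as $U(P)$ meets $U(P')$ for some $P'\in\mathcal L$. Let $(a,b)$ be the center of $P$.

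Suppose first that $b=1$ or $b=2$. Family (IV) accounts for $a\le z_9$ and $a\le z_8$ respectively. The set where $c_b$ exceeds the volume bound has exactly nine components beyond $z_9$ when $b=1$, by \cite[Thm.~1.1.2 and \S5]{ms}. It has exactly seven beyond $z_8$ when $b=2$, by \cite[Thm.~1.3]{fm}. Each component lies in a single set $U(P')$ with $P'$ exceptional. The nine pairs in Table~\ref{tab:spor} with $b=1$ therefore use up all the components on the first line. The six with $b=2$, together with the pair of (II) at $(6,2)$, use up those on the second. So $P\in\mathcal L$.

Now let $b\ne1,2$. If $(a,b)\notin R$, then the open set $U(P)$ meets the set $U(P')$ of a pair in (I)--(V). If $(a,b)\in R$, then it is a candidate by Lemma~\ref{lem:cand}. When $G<0$, Lemma~\ref{lem:list} shows that a pair from Table~\ref{tab:spor} is obstructive at $(a,b)$. When $G\ge0$, Lemma~\ref{lem:last} applies. In every case $P\in\mathcal L$.
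\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Fix a horizontal or vertical line. Where it meets $\{a\ge b\}$, the coordinate $b$ is bounded. The condition $e_B<1$ forces every finite slope in $B$ to lie within $1$ of $b$. So only finitely many pairs outside (IV) and (V) are obstructive on the line, and only finitely many $k$ in (V) are relevant.

Along a sequence in (IV) the multiplicity $m$ tends to infinity, so by \eqref{eq:error} the sets $U(P)$ approach the line $b=b_k$. For large $m$ the center lies on that line. The projection of $U(P)$ to the $a$-axis is then the interval found in Proposition~\ref{prop:known}, and these intervals are disjoint. Hence $b=b_k$ is the only horizontal or vertical line meeting infinitely many of these sets. In the same way, $a=k$ is the only such line for a sequence in (V).

On the lines $b\in\{1,3/2,2\}$ and $a\in\{4,5,\dots\}$, the pairs of the corresponding sequence contribute infinitely many corners. On every other line, Theorem~\ref{thm:main} expresses $c_b(a)$ as the maximum of the volume bound and finitely many functions $\mu_P$. Each of these is piecewise linear in $a$ and piecewise rational in $b$, with finitely many pieces. Both statements follow.
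\end{proof}

\end{document}
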